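\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ca}{\mathcal A}
\newcommand{\cd}{\mathcal D}
\newcommand{\ch}{\mathcal H}
\newcommand{\ck}{\mathcal K}
\newcommand{\cl}{\mathcal L}
\newcommand{\cq}{\mathcal Q}
\newcommand{\cu}{\mathcal U}
\newcommand{\bE}{\mathbf E}
\newcommand{\bL}{\mathbf L}
\newcommand{\bu}{\mathbf u}
\newcommand{\by}{\mathbf y}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sK}{\mathsf K}
\newcommand{\sT}{\mathsf T}
\newcommand{\jb}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
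\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Hyperbolic sine-Gordon model]{Hyperbolic sine-Gordon model:\\ Strichartz type estimates and Gibbs dynamics for $\beta^2<6\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the damped sine-Gordon wave equation on the two-dimensional torus, forced by space-time white noise and started from its Gibbs measure. For every $\beta^2<6\pi$ we prove that the renormalized approximations converge in law, globally in time, to a stationary Markov process. The Gibbs dynamics had been constructed only up to a value of $\beta^2$ slightly above $2\pi$, and $6\pi$ is the predicted critical value. The proof rests on a Strichartz type bound, H\"older continuous in time, for the imaginary chaos acting on waves. Young integration on Wiener space carries this bound from the linear to the nonlinear flow.
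\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{CDST}, Chen, Deya, Song and Tindel solve a wave equation with a rough potential by combining two facts. Strichartz type estimates for the wave kernel allow one to trade H\"older regularity in time against smoothing in space, and a large enough H\"older exponent allows Young integration. We apply this scheme to a problem that is not considered there, namely the hyperbolic sine-Gordon model on $\T^2=(\R/2\pi\Z)^2$:
\begin{equation}\label{e:sg}
\partial_t^2u+\partial_tu+(1-\Delta)u+\lambda\sin(\beta u)=\sqrt2\,\xi .
\end{equation}
Here $\xi$ is a space-time white noise, $\lambda\in\R$ and $\beta>0$.

Equation \eqref{e:sg} has to be renormalized, and we use the approximation of \cite{ORSW,Zine}. Let $\chi:\R^2\to[0,1]$ be smooth, radial and radially nonincreasing, equal to $1$ on $\{|x|\le1/2\}$ and to $0$ on $\{|x|\ge1\}$. For $N\ge1$, let $\Pi_N$ be the Fourier multiplier with symbol $\chi(n/N)$. Put $D=(1-\Delta)^{1/2}$. Let $\mu$ be the law of an independent pair $(u,v)$, where $u$ is the Gaussian free field with covariance $D^{-2}$ and $v$ is a spatial white noise. With $\gamma_N=\exp(\frac{\beta^2}2\E_\mu[(\Pi_Nu)(0)^2])$, consider
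\begin{equation}\label{e:sgN}
\partial_t^2u_N+\partial_tu_N+D^2u_N+\lambda\gamma_N\Pi_N\sin(\beta\Pi_Nu_N)=\sqrt2\,\xi .
\end{equation}
This equation preserves the Gibbs measure
\[
d\rho_N=Z_N^{-1}\exp\Big(\frac{\lambda\gamma_N}{\beta}\int_{\T^2}\cos(\beta\Pi_Nu)\,dx\Big)d\mu .
\]
The problem is to remove the cutoff from the resulting stationary dynamics. Write $\ch^s=H^s(\T^2)\times H^{s-1}(\T^2)$.

\begin{theorem}\label{thm:main}
Assume $0<\beta^2<6\pi$ and $\lambda\in\R$. Let $u_N$ solve \eqref{e:sgN} with initial data of law $\rho_N$, independent of $\xi$. Then for every $s>0$, the process $(u_N,\partial_tu_N)$ converges in law in $C(\R_+;\ch^{-s})$ as $N\to\infty$. The limit $(u,\partial_tu)$ is a stationary Markov process. Its invariant law is the sine-Gordon measure $\rho=\lim_N\rho_N$, and its transition semigroup is strongly continuous on $L^2(\rho)$.
\end{theorem}

The convergence holds along the full sequence. It comes from strong convergence of the transition semigroups, based on an estimate with a polynomial rate (Corollary \ref{cor:rate}).

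Theorem \ref{thm:main} should be compared with the following results.

\noindent (i) Oh, Robert, Sosoe and Wang \cite{ORSW} constructed the Gibbs dynamics for $\beta^2<2\pi$, and raised the question of larger values of $\beta^2$.

\noindent (ii) Zine \cite{Zine} reached $\beta^2<2\pi\big(1+\frac{3\sqrt{241}-41}{122}\big)$, a number smaller than $2.1\pi$. To our knowledge this is the largest range in the literature. He discovered a nonlinear smoothing effect for the imaginary chaos, and identified $6\pi$ as the critical value for \eqref{e:sg}. Theorem \ref{thm:main} covers the whole range below that value. In their ranges, \cite{ORSW,Zine} obtain convergence in probability or almost surely, which is stronger than the convergence in law proved here. The related sinh-Gordon model is treated in \cite{FZ}.

\noindent (iii) The parabolic model is locally well posed for $\beta^2<8\pi$ by \cite{HS,CHS}. For the measure itself in the range $\beta^2<6\pi$, see \cite{BK,BB,GM}. It is singular with respect to the free field once $\beta^2\ge4\pi$ (see \cite{GM}), so the reduction to Gaussian initial data used in \cite{ORSW,Zine} is not available in that range.

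Let us describe the strategy. Put $\Theta_k(u)=\gamma_k\cos(\beta\Pi_ku)$, and let $\Psi$ be the stationary solution of \eqref{e:sg} with $\lambda=0$. The estimates of Section \ref{sec:smoothing} yield
\begin{equation}\label{e:intro}
\Big\|\int_s^te^{\pm irD}\,\Pi_k\Theta_k(\Psi_r)\Pi_k\,e^{\pm irD}\,dr\Big\|_{L^2\to L^2}\lesssim k^{2\theta}|t-s|^{1-\theta},
\qquad \frac{\beta^2}{12\pi}<\theta<\frac12 .
\end{equation}
This is our counterpart of the estimates in \cite{CDST}. The loss of $2\theta$ derivatives is smaller than the derivative gained by the wave kernel, and the exponent $1-\theta$ is in the Young regime. Such a $\theta$ exists exactly when $\beta^2<6\pi$.

We do not apply Young integration to the equation itself. We first transport the Gibbs measure to a Gaussian measure. The nonlinearity then becomes the Gaussian divergence of an antisymmetric matrix, which is controlled by \eqref{e:intro}. Young integration is applied to the unitary flow generated by this vector field on Wiener space, and it shows that \eqref{e:intro} persists along the nonlinear dynamics. Finally we differentiate the transition semigroup with respect to the cutoff. An adapted shift of the noise shows that this derivative is integrable at infinity.

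Several tools are borrowed. The bounds on the effective potential follow Brydges and Kennedy \cite{BK} and Bauerschmidt and Bodineau \cite{BB}. The transport map is of the type introduced by Kim and Milman \cite{KM}, and used for the sine-Gordon measure by Shenfeld \cite{Sh}. Our function spaces are variants of those of Bourgain \cite{Bo}. Proposition \ref{prop:chaos} is related to the random tensor estimates of \cite{DNY}, which are combined with Young integration for wave equations in \cite{CLO}. The analysis of a generator on a Gaussian space is in the spirit of \cite{GP}, and the compensation of a perturbation by an adapted shift of the noise is in the spirit of \cite{HM}.

We leave three questions open.

\noindent (i) We do not prove that the limit is a measurable function of the initial data and the noise.

\noindent (ii) The noise is essential in Section \ref{sec:limit}, so the undamped deterministic equation is not covered.

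\noindent (iii) We make no claim for $\beta^2\ge6\pi$.

The paper is organized as follows. Section \ref{sec:effective} introduces the effective dynamics and the Gaussian coordinates. The Strichartz type estimates are proved in Section \ref{sec:smoothing} and transferred to the nonlinear flow in Section \ref{sec:young}. The cutoff is removed in Section \ref{sec:limit}. Appendix \ref{sec:app} contains the bounds on the effective potential.

\begin{notation}
We set $\al=\beta^2/4\pi<3/2$, so that $\gamma_k\asymp k^\al$, and we call $\theta$ \emph{admissible} if $\al/3<\theta<1/2$. We write $\jb n=(1+|n|^2)^{1/2}$. For real $k\ge0$, $E_k$ is the space of real trigonometric polynomials with frequencies $|n|\le k$. It carries the $L^2$ norm $|\cdot|$, and is complexified when needed. We set $\bE_k=E_k\times E_k$. The space $C_b^\infty$ consists of bounded smooth functions with bounded derivatives of all orders. The symbol $\|\cdot\|_p$ is the $L^p$ norm of a random variable, and $\|\cdot\|$ is the operator norm on a Hilbert space. Implicit constants may depend on $\beta,\lambda,\chi$, on the exponents and on a fixed time horizon $T_0$. They never depend on the cutoffs $k,K,N$. We always assume $N$ large.
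\end{notation}

\section{Effective dynamics}\label{sec:effective}

For fixed $N$, we interpolate between the linear equation and \eqref{e:sgN} by a family of equations indexed by $k\in[0,N]$. The dependence on $N$ is suppressed until Section \ref{sec:proof}.

\subsection{Effective potentials}

The operator $\Pi_1$ is the projection on constants. For $0\le k\le1$ we set $\Pi_k=k\Pi_1$. Let $\dot\Pi_k=\partial_k\Pi_k$ and $\dot C_k=2\Pi_k\dot\Pi_kD^{-2}\ge0$. Let $\zeta_k$ be a centered Gaussian field with covariance $\int_k^N\dot C_j\,dj$, and define
\[
V_k(\vp)=-\log\E\exp\Big(\frac{\lambda\gamma_N}\beta\int_{\T^2}\cos\beta(\vp+\zeta_k)\,dx\Big),\qquad U_k(u)=V_k(\Pi_ku).
\]
The gradient $\nabla V_k$ and the Hessian $V_k''$ refer to the restriction of $V_k$ to $E_k$. The probability measure $\mu_k=Z_N^{-1}e^{-U_k}\mu$ is invariant for
\begin{equation}\label{e:eff}
du=v\,dt,\qquad dv=-\big(v+D^2u+\nabla U_k(u)\big)dt+\sqrt2\,dW ,
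\end{equation}
where $W$ is a cylindrical Wiener process. This is a finite-dimensional Langevin equation on $\bE_k$, and the other modes evolve linearly and independently. It is linear for $k=0$ and equals \eqref{e:sgN} for $k=N$. We denote its generator by $\cl_k$ and its semigroup by $P_t^k$.

In equilibrium, $(u_{T-t},-v_{T-t})_{t\le T}$ has the same law as $(u_t,v_t)_{t\le T}$. Moreover, integration by parts gives
\begin{equation}\label{e:form}
\int g\,\cl_kf\,d\mu_k=\int\big(-\jb{\nabla_vg,\nabla_vf}+\jb{\nabla_vg,\nabla_uf}-\jb{\nabla_ug,\nabla_vf}\big)\,d\mu_k .
\end{equation}

The next proposition is proved in Appendix \ref{sec:app}.

\begin{proposition}\label{prop:V}
There is $c>0$ such that the following holds for $0\le k\le N$.

\noindent\textup{(i)} The map $\nabla V_k$ extends holomorphically to the strip $\|\mathrm{Im}\,\vp\|_{L^\infty}<c$ around $E_k$. On this strip,
\[
|\jb{\nabla V_k(\vp),h}|\lesssim\jb k^\al\|h\|_{L^1},\qquad h\in E_k .
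\]
\textup{(ii)} For $k\ge1$ and $\vp,h,h'\in E_k$,
\begin{equation}\label{e:hess}
\Big|\jb{h,V_k''(\vp)h'}-\lambda\beta\gamma_k\int_{\T^2}\cos(\beta\vp)hh'\,dx\Big|\lesssim k^{2\al-2}|h||h'| .
\end{equation}
\textup{(iii)} For fixed $k$, $\nabla V_k$ converges locally uniformly on $E_k$ as $N\to\infty$.
\end{proposition}

\subsection{Gaussian coordinates}

Define a vector field and its flow by
\[
\sfb_k(u)=-D^{-2}\dot\Pi_k\nabla V_k(\Pi_ku),\qquad \partial_kX_k=\sfb_k(X_k),\qquad X_0=\mathrm{id}.
\]
The map $X_k$ acts as a diffeomorphism on $E_k$ and as the identity on the other modes. Let $G_k=(X_k')^{-1}$ be the inverse of its Jacobian. Then
\begin{equation}\label{e:G}
\partial_kG_k=-G_k\,\sfb_k'(X_k),\qquad \sfb_k'(u)=-D^{-2}\dot\Pi_kV_k''(\Pi_ku)\Pi_k .
\end{equation}
The kernel of $D^{-2}\dot\Pi_k$ belongs to $E_k$ and has $L^1$ norm $O(\jb k^{-3})$. Hence Proposition \ref{prop:V} and Cauchy's estimate give
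\begin{equation}\label{e:b}
\|\sfb_k\|_{L^\infty}+\|\sfb_k'\|_{L^\infty\to L^\infty}\lesssim\jb k^{\al-3},\qquad \|\sfb_k'\|\lesssim\jb k^{\al-3}.
\end{equation}
The first bound holds on an $L^\infty$ strip of fixed width, and the second at real points.

Let $\nu$ be the law of a pair $w=(q,v)$ of independent white noises, and set $\mathbf X_k(w)=(X_k(D^{-1}q),v)$.

\begin{lemma}\label{lem:transport}
\textup{(i)} The map $\mathbf X_k$ sends $\nu$ to $\mu_k$.

\noindent\textup{(ii)} The maps $X_k^{\pm1}$ are uniformly Lipschitz for the $L^\infty$ distance. The maps $X_k-\mathrm{id}$ and $G_k$ extend holomorphically to an $L^\infty$ strip of fixed width around $E_k$. There they are uniformly bounded, in $L^\infty$ and as operators on $L^\infty$ respectively.

\noindent\textup{(iii)} For $K\ge1$, the operator $M_K=D(G_K-1)$ satisfies
\begin{equation}\label{e:M}
\Big\|M_K-\lambda\beta\int_1^KD^{-1}\dot\Pi_k\,\Theta_k(X_k)\,\Pi_k\,dk\Big\|\lesssim1 .
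\end{equation}
\end{lemma}

\begin{proof}
By the definition of $V_k$,
\[
\partial_ke^{-U_k(u)}=-\tfrac12\mathrm{Tr}\big[\dot C_k(e^{-V_k})''(\Pi_ku)\big]+\jb{\dot\Pi_ku,(\nabla e^{-V_k})(\Pi_ku)} .
\]
Multiply by a test function $f$ and integrate the last term by parts under $\mu$. The traces cancel, leaving $\partial_k\int f\,d\mu_k=\int\jb{\sfb_k,\nabla_uf}\,d\mu_k$. This continuity equation and $\mu_0=\mu$ prove (i). Item (ii) follows from \eqref{e:b} and Gronwall's lemma, since $\jb k^{\al-3}$ is integrable.

For (iii), relation \eqref{e:G} gives
\[
M_K=-\int_0^KD\sfb_k'\,dk-\int_0^KM_k\sfb_k'\,dk .
\]
Since $\|D\sfb_k'\|\lesssim\jb k^{\al-2}$, Gronwall's lemma yields $\|M_k\|\lesssim\jb k^{1/2}$. The second integral is therefore bounded by $\int\jb k^{\al-5/2}dk<\infty$. In the first one we insert \eqref{e:hess}, which creates an error bounded by $\int\jb k^{2\al-4}dk<\infty$.
\end{proof}

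We write $\tilde f=f\circ\mathbf X_k$, and we denote by $\tilde P_t^k$ the semigroup $P_t^k$ in the coordinates $w$. All these semigroups act on the same space $L^2(\nu)$. Since $\nabla_uf=G_k^{\top}D\nabla_q\tilde f$, formula \eqref{e:form} shows that \eqref{e:eff} becomes
\begin{equation}\label{e:w}
dw=\big(\bL w+B(w)\big)dt+\sqrt2\,(0,dW),\qquad B_j=\sum_i(w_i-\partial_i)A_{ij},
\end{equation}
in any orthonormal basis of $\bE_k$. Here
\[
\bL=\begin{pmatrix}0&D\\-D&-1\end{pmatrix},\qquad A(w)=\begin{pmatrix}0&-M_k\\M_k^{\top}&0\end{pmatrix},
\]
and $M_k$ is evaluated at $D^{-1}q$. Note that $A$ is antisymmetric.

\section{Smoothing effect near the light cone}\label{sec:smoothing}

In this section $k\ge1$ is fixed, and $\Psi$ is the stationary solution of the linear equation.

\subsection{Spaces adapted to the cone}

Set
\[
\Lambda_n=(\jb n^2+k)^{1/2},\qquad \ka_n=\frac k{\Lambda_n},\qquad \mathsf m(\tau,n)=1+\frac{\big||\tau|-\jb n\big|}{\ka_n}.
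\]
We also regard $\Lambda$ and $\ka$ as Fourier multipliers. For $|n|\le3k$ we have $1\lesssim\ka_n\le\Lambda_n$. Furthermore $\sum_{|n|\le3k}\ka_n\lesssim k^2$.

\begin{definition}
For $h:\R\to E_k$ with space-time Fourier transform $\hat h$, let $\|h\|_{Y^b_k}=\|\mathsf m^b\hat h\|_{L^2(\R\times\Z^2)}$. For $L\in\{2,4,8,\dots\}$, let $Q_L$ be the Fourier projection on $S_L=\{|n|\le k,\ \mathsf m\le L\}$. For a bounded function $f$ on $\R\times\T^2$, acting by multiplication on $L^2(\R\times\T^2)$, put
\[
[f]_{k,\theta}=\sup_L\,(k^2L)^{-\theta}\|Q_LfQ_L\| .
\]
\end{definition}

Decompose $g$ and $h$ dyadically in $\mathsf m$, and bound each pair of pieces by using the larger of the two values of $L$. For $b>\theta$ this gives
\begin{equation}\label{e:bil}
|\jb{g,fh}_{L^2}|\lesssim k^{2\theta}[f]_{k,\theta}\big(\|g\|_{Y_k^b}\|h\|_{Y_k^0}+\|g\|_{Y_k^0}\|h\|_{Y_k^b}\big).
\end{equation}

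The following lemma produces the H\"older regularity in time.

\begin{lemma}\label{lem:waves}
Let $I_i$ be disjoint intervals of length at most $\ell\le T_0$. On $I_i$, let $h_i$ be an $\bE_k$-valued solution of $\dot h_i=\bL h_i+f_i$. Then for $0\le b<1/2$,
\[
\Big\|\sum_i\1_{I_i}h_i\Big\|_{Y_k^b}\lesssim\ell^{\frac12-b}\,\mathsf e,\qquad\text{where}\quad \mathsf e^2=\sum_i\Big(\sup_{I_i}|h_i|^2+\|f_i\|^2_{L^2(I_i)}\Big).
\]
\end{lemma}

\begin{proof}
The case $b=0$ is clear. Let $\bL_0$ be the antisymmetric part of $\bL$, and let $g(t)=e^{-t\bL_0}\sum_i\1_{I_i}h_i(t)$. At most two indices $i$ contribute to $g(t+s)-g(t)$. Inside $I_i$ we have $|\dot g|\le|h_i|+|f_i|$. Hence $\|g(\cdot+s)-g\|_{L^2}^2\lesssim\min(|s|,\ell)\mathsf e^2$. Integration against $|s|^{-1-2b}ds$ gives $\|g\|_{H^b(\R)}\lesssim\ell^{1/2-b}\mathsf e$. To conclude, note that the eigenvalues of $\bL_0$ are $\pm i\jb n$, and that $\mathsf m\lesssim1+|\tau\mp\jb n|$ for both signs.
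\end{proof}

\subsection{Strichartz type estimates}

We use two classical Gaussian inequalities. The first is the Maurey--Pisier inequality \cite[Theorem 2.2]{Pi}. If $\psi,\psi'$ are independent copies of a centered Gaussian vector and $\Gamma$ is a $C^1$ Lipschitz map with values in a Banach space, then
\begin{equation}\label{e:MP}
\|\Gamma(\psi)-\E\Gamma(\psi)\|_p\le\tfrac\pi2\|\Gamma'(\psi)\psi'\|_p .
\end{equation}
The second is the iterated noncommutative Khintchine inequality \cite{LP,HP}. Let $g^a_i$ be independent standard Gaussian variables, let $T_{\mathbf i}$ be operators indexed by $\mathbf i=(i_1,\dots,i_m)$, and let $\mathfrak S_p$ be the Schatten class, with $p\ge2$. Then
\begin{equation}\label{e:NC}
\Big\|\sum_{\mathbf i}g^1_{i_1}\cdots g^m_{i_m}T_{\mathbf i}\Big\|_{L^p(\mathfrak S_p)}\le C_{p,m}\max_{\mathcal I\subset\{1,\dots,m\}}\big\|[T_{\mathbf i}]_{\mathcal I}\big\|_{\mathfrak S_p}.
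\end{equation}
Here $[T_{\mathbf i}]_{\mathcal I}$ is the block matrix with rows indexed by $(i_a)_{a\in\mathcal I}$ and columns indexed by $(i_a)_{a\notin\mathcal I}$.

The imaginary chaos $\vartheta_k=\gamma_ke^{i\beta\Pi_k\Psi}$ has modulus of order $k^\al$. Its compression to a small set of frequencies is much smaller.

\begin{proposition}\label{prop:chaos}
Let $I\subset[0,1]$ be an interval. Let $S\subset\R\times\Z^2$ have measure at most $\mathsf s$, where $\mathsf s\ge1$, and let $Q$ be the Fourier projection on $S$. Then for all $\ep>0$ and $p<\infty$,
\[
\big\|\,\|Q\1_I\vartheta_kQ\|\,\big\|_p\lesssim k^\ep\,\mathsf s^{\al/3}.
\]
\end{proposition}

\begin{proof}
We may assume that $\mathsf s\le k^3$ and that $p$ is large.

\noindent\textit{Step 1: Decomposition in scales.} Let $j$ run through the numbers $k,k/2,k/4,\dots$ that are at least $2$, and let $j_0\in[1,2)$ be the next one. In law, $\Pi_k\Psi=\Pi_{j_0}\Psi+\sum_j\psi_j$, with independent terms and $\psi_j$ distributed as $(\Pi_j^2-\Pi_{j/2}^2)^{1/2}\Psi$. We realize $\vartheta_j$ by means of the partial sums, so that $(\vartheta_j)$ is a martingale.

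With $\varpi_n=(\jb n^2-\frac14)^{1/2}$, the covariance of $\psi_j$ is
\[
c_j(t,x)=\frac{e^{-|t|/2}}{4\pi^2}\sum_n\frac{\chi^2(n/j)-\chi^2(2n/j)}{\jb n^2}\Big(\cos t\varpi_n+\frac{\sin|t|\varpi_n}{2\varpi_n}\Big)e^{in\cdot x}.
\]
For $a$ in a bounded set of smooth functions supported in a fixed annulus, the standard bound on a dyadic block of the wave kernel reads
\[
\Big|\int_{\R^2}e^{i(x\cdot\eta\pm t|\eta|)}a(\eta/j)\,d\eta\Big|\lesssim j^2(1+j|t|)^{-1/2}\big(1+j\big||x|-|t|\big|\big)^{-10}.
\]
For $|t|\le1$, the factor $e^{\pm it(\varpi_\eta-|\eta|)}$ can be absorbed in $a$. Poisson summation then gives $|c_j(z)|\lesssim(1+j|z|)^{-1/2}$ for $z\in[-1,1]\times\T^2$. Consequently
\begin{equation}\label{e:c7}
\int_{[-1,1]\times\T^2}|c_j|^7\,dz\lesssim j^{-3}.
\end{equation}

\noindent\textit{Step 2: Extraction of independent fields.} Write $\mathcal N(f)=\|\,\|Q\1_IfQ\|\,\|_p$. Let $h$ be a field independent of the martingale. We apply \eqref{e:MP} conditionally to each martingale increment and get
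\[
\mathcal N(\vartheta_jh)\le\mathcal N(\vartheta_{j_0}h)+C\sum_{j'\le j}\mathcal N(\vartheta_{j'}\psi'_{j'}h),
\]
where $\psi'_{j'}$ is a new independent copy of $\psi_{j'}$. Iterate this $13$ times. Then $\mathcal N(\vartheta_k)$ is bounded by $O((\log2k)^{13})$ terms of the form $\mathcal N(\vartheta_j\psi^1\cdots\psi^m)$. In each term the $\psi^a$ are independent of one another and of $\vartheta_j$, and have scales $j_a\ge j$. Moreover $m\le13$, and either $m=13$ or $j=j_0$.

\noindent\textit{Step 3: Bound on one term.} Condition on $\vartheta_j$, and take Karhunen--Lo\`eve expansions $\1_I\psi^a=\sum_ig_i^ae_i^a$. The block matrices in \eqref{e:NC} are $R_{\mathcal I}\vartheta_jR_{\mathcal I^c}^*$, where
\[
R_{\mathcal I}f=\Big(Q\Big[\1_If\prod_{a\in\mathcal I}e^a_{i_a}\Big]\Big)_{(i_a)_{a\in\mathcal I}} .
\]
Since $\|Q\|\le1$, we have $\|R_{\mathcal I}\|^2\le\prod_{a\in\mathcal I}c_{j_a}(0)\lesssim1$.

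On $I\times\T^2$, the kernel of $R_{\mathcal I}^*R_{\mathcal I}$ is the kernel of $Q$ multiplied by $\prod_{a\in\mathcal I}c_{j_a}(z-z')$. The kernel of $Q$ is $O(\mathsf s)$, so $\|R_{\mathcal I}\|^2_{\mathfrak S_2}\lesssim\mathsf s$. If $|\mathcal I|\ge7$, then Schur's test, H\"older's inequality and \eqref{e:c7} also give $\|R_{\mathcal I}\|^2\lesssim\mathsf sj^{-3}$.

When $m=13$, one of $\mathcal I$ and $\mathcal I^c$ has at least seven elements. Since $\al<3/2$, we obtain
\[
\|R_{\mathcal I}\vartheta_jR_{\mathcal I^c}^*\|\lesssim j^\al\min(1,\mathsf s^{1/2}j^{-3/2})\le\mathsf s^{\al/3}.
\]
For $j=j_0$ the left-hand side is $O(1)$. In both cases the $\mathfrak S_2$ norm is $O(k^3)$, so the $\mathfrak S_p$ norm is $O(k^{6/p}\mathsf s^{\al/3})$. The claim follows from \eqref{e:NC}.
\end{proof}

We now specialize to neighborhoods of the cone and insert the transport map.

\begin{corollary}\label{cor:free}
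For admissible $\theta$, $p<\infty$ and any interval $I\subset[0,1]$,
\[
\big\|\,[\1_I\Theta_k(X_k(\Psi))]_{k,\theta}\big\|_p\lesssim1 .
\]
\end{corollary}

\begin{proof}
We have $\Theta_k(X_k(\Psi))=\mathrm{Re}(\vartheta_kF)$, where
\[
F=\exp\Big(i\beta\Pi_k\int_0^k\sfb_j(X_j(\Psi))\,dj\Big).
\]
The function $\sfb_j(X_j(\Psi_t))$ belongs to $E_j$. It is $O(\jb j^{\al-3})$ by \eqref{e:b}, so its spatial gradient is $O(\jb j^{\al-2})$. It depends only on the projection $\Psi_{\le j}$ of $\Psi$ on $E_j$, and its time derivative is $O(\jb j^{\al-3}\|\partial_t\Psi_{\le j}\|_{L^\infty})$. The Gaussian field $\partial_t\Psi_{\le j}$ has variance $O(\jb j^2)$, and the usual chaining bound shows that its supremum on $[0,1]\times\T^2$ is $O(\jb j^{1+\ep})$ in every $L^p$. Thus the space-time $C^{1/2}$ norm of $\sfb_j(X_j(\Psi))$ is $O(\jb j^{\al-5/2+\ep})$ in every $L^p$. This is integrable in $j$ for small $\ep$, so $\|F\|_{C^{1/2}}$ has bounded moments.

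Extend $F$ as a constant in time outside $[0,1]$. A space-time Littlewood--Paley decomposition gives $F=\sum_{M\le k}F_M+F_>$. Here $F_M$ has spectrum in the ball of radius $2M$, and
\[
\|F_M\|_{L^\infty}\lesssim M^{-1/2}\|F\|_{C^{1/2}},\qquad \|F_>\|_{L^\infty}\lesssim k^{-1/2}\|F\|_{C^{1/2}}.
\]
The term $\vartheta_kF_>$ is harmless, because $k^{\al-1/2}\le k^{2\al/3}$.

The range of $F_MQ_L$ has spectrum in the $2M$-neighborhood of $S_L$. If $|n-n'|\le2M$, then $\ka_{n'}\le3M\ka_n$. Hence this neighborhood lies in $\{|n|\le3k,\ \mathsf m\lesssim LM\}$, which has measure $O(k^2LM)$. Proposition \ref{prop:chaos} and H\"older's inequality give
\[
\big\|\,\|Q_L\1_I\vartheta_kFQ_L\|\,\big\|_p\lesssim k^\ep\sum_MM^{-1/2}(k^2LM)^{\al/3}\lesssim k^\ep(k^2L)^{\al/3}.
\]
It remains to divide by $(k^2L)^\theta$ and to sum over $L$.
\end{proof}

\section{Young integration on Wiener space}\label{sec:young}

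We now fix $1\le K\le N$ and consider \eqref{e:w} on $\bE_K$, with $k=K$. The goal is to prove Corollary \ref{cor:free} with the nonlinear solution in place of the linear one.

\subsection{A measure preserving flow}

Equip $\Omega=C([0,1];\bE_K)$ with the law of the linear solution $\omega=(D\Psi,\partial_t\Psi)$ on $\bE_K$. Its Cameron--Martin space $\mathfrak H$ consists of the paths satisfying $\dot h=\bL h+(0,\sqrt2f)$ with $f\in L^2$, and $\|h\|^2_{\mathfrak H}=|h(0)|^2+\|f\|_{L^2}^2$. Let $\cd$ be the Malliavin derivative. Let $J_r:\bE_K\to\mathfrak H$ be the adjoint of evaluation at time $r$. It is an isometry, and $(J_re)(t)=e^{(t-r)\bL}e$ for $t\ge r$. Set
\[
\mathbb A_r=J_rA(\omega(r))J_r^*,\qquad \ca_rF=\jb{J_rB(\omega(r)),\cd F}_{\mathfrak H}.
\]
Gaussian integration by parts and the antisymmetry of $A$ give
\begin{equation}\label{e:skew}
\E[H\,\ca_rF]=\E\jb{\cd H,\mathbb A_r\cd F}_{\mathfrak H}.
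\end{equation}

Let $\Phi_{s,r}$ be the flow on $\Omega$ of the vector field $\omega\mapsto J_rB(\omega(r))$, and put $\Phi_r=\Phi_{0,r}$.

\begin{lemma}\label{lem:flow}
The maps $\Phi_r$ are measure preserving bijections of $\Omega$. The process $w_r=\Phi_r(\omega)(r)$ is a stationary solution of \eqref{e:w}.
\end{lemma}

\begin{proof}
For fixed $K$, both $B$ and $B'$ grow at most linearly. So the flow is global and invertible, and its derivative is bounded by $\exp(C_K(1+\|\omega\|_\infty))$, which is integrable. For $F\in C^1_b(\Omega)$ we may therefore write
\[
\partial_s\E[F\circ\Phi_{s,r}]=-\E[\ca_s(F\circ\Phi_{s,r})]=0,
\]
by \eqref{e:skew} with $H=1$. This proves the first claim. The second follows from $w_t=\omega(t)+\int_0^te^{(t-r)\bL}B(w_r)\,dr$, which is the mild form of \eqref{e:w}.
\end{proof}

Consequently $\cu_rF=F\circ\Phi_r$ defines unitary operators on $L^2(\Omega)$, and $\partial_r\cu_rF=\cu_r\ca_rF$ for smooth $F$. This linear equation has a driver of Young type.

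\begin{lemma}\label{lem:driver}
For admissible $\theta$, there is a random variable $\ck_0$ with uniformly bounded moments of all orders such that
\[
\Big\|\int_I\mathbb A_r\,dr\Big\|\le\ck_0|I|^{1-\theta}\quad\text{for all intervals }I\subset[0,1].
\]
\end{lemma}

\begin{proof}
We must bound $\int_I\jb{h(r),A(\omega(r))h'(r)}dr$ for unit vectors $h,h'\in\mathfrak H$. The remainder in \eqref{e:M} contributes $O(|I|)$. By Lemma \ref{lem:waves}, the projections of $\1_Ih$ and $\1_Ih'$ on $\bE_k$ have $Y_k^b$ norm $O(|I|^{1/2-b})$. Choose an admissible $\theta_0<\theta$. Since $\|D^{-1}\dot\Pi_k\|\lesssim k^{-2}$, inequality \eqref{e:bil} with exponents $(\theta_0,\theta)$ bounds the main term by a constant times
\[
|I|^{1-\theta}\int_1^Kk^{2\theta_0-2}\,[\1_{[0,1]}\Theta_k(X_k(\Psi))]_{k,\theta_0}\,dk .
\]
We conclude by Corollary \ref{cor:free} and $2\theta_0<1$.
\end{proof}

\subsection{Transfer to the nonlinear dynamics}

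Here is the main result of this section. Its second part will only be used for tightness.

\begin{proposition}\label{prop:transfer}
Let $\theta$ be admissible, $p<\infty$ and $\ep>0$.

\noindent\textup{(i)} If $u$ is the stationary solution of \eqref{e:eff} with $k=K$, then for $T\le T_0$,
\[
\big\|\,[\1_{[0,T]}\Theta_K(u)]_{K,\theta}\big\|_p\lesssim1 .
\]
\textup{(ii)} If $\phi(w)=e^{i\jb{v,e}}$ with $e\in E_K$ and $|e|\le1$, then for $r\le1$,
\[
\|\phi(w_r)-\phi(\omega(r))\|_p\lesssim K^\ep r^{1/2}+K^{-1}.
\]
\end{proposition}

\begin{proof}
We may assume that $\ep$ is small and $K$ is large. Random variables below come in families, indexed by $K$, $N$ and auxiliary parameters such as times or basis vectors. All bounds are uniform in these parameters.

\noindent\textit{Step 1: Tame functionals.} Call a family \emph{negligible} if its $L^2$ norm is $O(K^{-j})$ for every $j$. Call it \emph{tame} if there is an exponent $C$ such that
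\[
\|\cd^jF\|_{L^p(\Omega;\mathfrak H^{\otimes j})}\le C_{j,p}K^C\quad\text{for all }j\ge0,\ p<\infty .
\]
Tameness is preserved by products, by derivatives along unit vectors, by integration in time, and by sums of polynomially many terms.

Suppose that $f$ is holomorphic and bounded by $K^C$ on an $L^\infty$ strip of fixed width around $E_K$. Then $f(\Psi_r)$ is tame. Indeed, $\|\cd^jf(\Psi_r)\|^2_{\mathfrak H^{\otimes j}}$ is the average of $|f^{(j)}(\Psi_r)(h_1,\dots,h_j)|^2$ over independent free fields $h_i$ in $E_K$. Cauchy's estimate bounds it by $C_jK^{2C}(\E\|h_1\|_{L^\infty}^2)^j$, and $\E\|h_1\|^2_{L^\infty}\lesssim(\log K)^2$. By Lemma \ref{lem:transport}(ii), the entries of $A(\omega(r))$ and the values of $\Theta_K(X_K(\Psi_r))$ are thus tame. It follows that $\ca_r$ preserves tameness.

Let $\mathsf P$ be the projection on the Wiener chaoses of order at most $K^\ep$. If $F$ is tame, then $(1-\mathsf P)F$ and $\cd(1-\mathsf P)F$ are negligible, because $C$ does not depend on $j$.

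\noindent\textit{Step 2: A truncated Young equation.} Put $\eta=1-\theta>1/2$, and define $t_*$ by $t_*^\eta=K^{-3\ep}$. Fix $I=[0,t]$ with $t\le t_*$, and an admissible $\theta_0<\theta$. Let $\Omega_0$ be the event on which both $\ck_0$ and $[\1_I\Theta_K(X_K(\Psi))]_{K,\theta_0}$ are at most $K^\ep$. Its complement has probability $O(K^{-j})$ for every $j$. Define
\[
\hat\ca_r=\mathsf P\,\cd^*\,\1_{\Omega_0}\mathbb A_r\,\cd\,\mathsf P .
\]
Since $\|\cd\mathsf P\|^2\le K^\ep$, these are bounded skew-adjoint operators on $L^2(\Omega)$, and
\[
\|\hat\ca_r\|\lesssim K,\qquad\Big\|\int_s^{s'}\hat\ca_r\,dr\Big\|\le K^{2\ep}|s'-s|^\eta .
\]
For tame $F$, formula \eqref{e:skew} gives
\begin{equation}\label{e:AA}
(\ca_r-\hat\ca_r)F=(1-\mathsf P)\ca_rF+\mathsf P\cd^*\mathbb A_r\big(\1_{\Omega_0^c}\cd F+\1_{\Omega_0}\cd(1-\mathsf P)F\big),
\end{equation}
and the right-hand side is negligible.

Let $\hat\cu_r$ be the unitary solution of $\partial_r\hat\cu_r=\hat\cu_r\hat\ca_r$ with $\hat\cu_0=1$. Then $\hat\cu_r=\sum_j\hat\cu^{(j)}_{0,r}$, where
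\[
\hat\cu^{(j)}_{s,r}=\int_{s<r_1<\dots<r_j<r}\hat\ca_{r_1}\cdots\hat\ca_{r_j}\,dr_1\cdots dr_j .
\]
We now use Young's estimate \cite{Yo}, obtained by comparing dyadic Riemann sums as in \cite[Section 4.1]{CDST}. Since $2\eta>1$, any operator-valued path $\mathcal Y$ with $\eta$-H\"older seminorm $[\mathcal Y]_\eta$ satisfies
\[
\Big\|\int_s^{s'}(\mathcal Y_r-\mathcal Y_s)\hat\ca_r\,dr\Big\|\lesssim[\mathcal Y]_\eta K^{2\ep}|s'-s|^{2\eta}.
\]
By induction, $[\hat\cu^{(j)}_{s,\cdot}]_\eta\le K^{2\ep}(CK^{-\ep})^{j-1}$ on $[s,t_*]$. Therefore, on $[0,t_*]$,
\begin{equation}\label{e:young}
\|\hat\cu^{(j)}_{s,r}\|\le(CK^{-\ep})^j,\qquad[\hat\cu]_\eta\lesssim K^{2\ep}.
\end{equation}

\noindent\textit{Step 3: Comparison with the true flow.} Define $\cu^{(j)}$ like $\hat\cu^{(j)}$, with $\ca$ in place of $\hat\ca$. For tame $F$ and $r\le t_*$, iteration of $\partial_r\cu_r=\cu_r\ca_r$ gives
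\[
\cu_rF=\sum_{j\le J}\cu^{(j)}_{0,r}F+\int_0^r\cu_s\,\ca_s\,\cu^{(J)}_{s,r}F\,ds .
\]
Each $\cu^{(j)}_{s,r}F$ is tame, and it differs from $\hat\cu^{(j)}_{s,r}F$ by a negligible term, by \eqref{e:AA}. Since $\cu_s$ is an isometry, \eqref{e:AA} and \eqref{e:young} show that the last integral has $L^2$ norm $O(K^{C-J\ep})$, with $C$ independent of $J$. The same argument applies to $\cu_r^{-1}$, by running the flow backwards from time $r$.

Call $F$ \emph{almost tame} if, for each $j$, it lies within $O(K^{-j})$ of a tame family in $L^2$. We have shown that $\cu_r^{\pm1}$ preserves this class, and agrees on it with $\hat\cu_r^{\pm1}$ up to negligible terms. The class is also preserved by multiplication with a tame function bounded by $K^C$. Finally, $\1_{\Omega_0^c}F$ is negligible for almost tame $F$.

Multiplication by $f(w_r)$ is the operator $\cu_rf(\omega(r))\cu_r^{-1}$. We conclude the following. If $f(\omega(r))$ is tame, $|f|\le K^C$ and $F$ is almost tame, then $f(w_r)F$ is almost tame and
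\begin{equation}\label{e:conj}
f(w_r)F-\hat\cu_r\1_{\Omega_0}f(\omega(r))\hat\cu_r^{-1}F\quad\text{is negligible.}
\end{equation}

\noindent\textit{Step 4: Proof of \textup{(i)}.} Let $u_r$ be the first component of $\mathbf X_K(w_r)$. Consider the random operator $\sT=Q_L\1_I\Theta_K(u)Q_L$. For $L\ge K$ we use the deterministic bound $\|\Theta_K\|_{L^\infty}\lesssim(K^2L)^{\al/3}$ directly on $[0,T]$. So we assume $L\le K$. On $L^2(\Omega\times\R\times\T^2)$ define
\[
\hat\sT=Q_L\,\hat\cu\,\1_{\Omega_0}\1_I\Theta_K(X_K(\Psi))\,\hat\cu^{-1}Q_L ,
\]
where $\hat\cu$ acts as $\hat\cu_r$ at time $r$, and is extended as a constant outside $I$.

The operator $\hat\cu^{-1}$ has norm $O(K^{2\ep})$ on $L^2(\Omega;Y_K^\theta)$. To see this, fix a spatial frequency $n$, split according to the sign of $\tau$, and remove the factor $e^{\pm i\jb nt}$. The squared norm becomes
\[
\|g\|_{L^2}^2+\ka_n^{-2\theta}\iint\frac{\|g(t)-g(s)\|_2^2}{|t-s|^{1+2\theta}}\,ds\,dt ,
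\]
up to constants. The claim follows from \eqref{e:young}, $\eta>\theta$ and $\ka_n\gtrsim1$. Inequality \eqref{e:bil} on $\Omega_0$ now yields
\[
\|\hat\sT\|\lesssim K^{2\theta_0+3\ep}L^\theta .
\]

Let $e\in L^2(\R\times\T^2)$ be a deterministic unit vector. The kernel of $Q_L$ and the function $Q_Le$ are bounded by a power of $K$. By induction on $m$ and \eqref{e:conj}, the values of $\sT^me$ are almost tame and $\sT^me-\hat\sT^me$ is negligible. Hence $\E\|\sT^me\|_{L^2}^2\lesssim_m1+\|\hat\sT\|^{2m}$.

The operator $\sT$ is self-adjoint, so
\[
\|\sT\|^{m+1}=\|\sT^{m+1}\|\le\gamma_K\|\sT^mQ_L\1_I\|_{\mathfrak S_2}.
\]
The deterministic operator $Q_L\1_I$ satisfies $\|Q_L\1_I\|^2_{\mathfrak S_2}\lesssim K^3$. Using its singular value decomposition, we get $\E\|\sT\|^{2m+2}\lesssim_mK^6(1+\|\hat\sT\|^{2m})$. For large $m$ this gives
\[
\big\|\,\|\sT\|\,\big\|_p\lesssim K^{2\theta_0+4\ep}L^\theta .
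\]
The interval $[0,T]$ splits into $O(K^{6\ep})$ intervals of length at most $t_*$, to which this bound applies by stationarity. There are $O(K^\ep)$ dyadic values $L\le K$. Thus (i) follows once $11\ep\le2(\theta-\theta_0)$.

\noindent\textit{Step 5: Proof of \textup{(ii)}.} Let $Z=\phi(w_r)-\phi(\omega(r))$ with $r\le t_*$. By \eqref{e:conj}, multiplication by $Z$ agrees on almost tame families, up to negligible terms, with an operator of norm at most $2\|\hat\cu_r-1\|\lesssim K^{2\ep}r^\eta$. Apply it $m$ times to the constant $1$. This gives $\|Z\|_{2m}\lesssim K^{2\ep}r^\eta+K^{-1}$. For $r\ge t_*$ we simply have $|Z|\le2\le2K^{3\ep}r^\eta$. Since $\ep$ is arbitrary, (ii) follows.
\end{proof}

\section{Removal of the cutoff}\label{sec:limit}

Fix an admissible $\theta$, a number $b\in(\theta,1/2)$, and set $\delta=1-2\theta>0$. Let $1\le K\le N$ and $T\le T_0$. Let $\bu=(u,v)$ be the stationary solution of \eqref{e:eff} on $\bE_K$ with $k=K$. The multipliers $\Lambda,\ka$ are those of scale $K$, and we write $Y^{\pm b}=Y_K^{\pm b}$.

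Consider the operator $\mathcal V=\1_{[0,T]}(r)V_K''(\Pi_Ku_r)$ on $L^2(\R;E_K)$. Since $2\al-2\le2\theta$, relations \eqref{e:hess}, \eqref{e:bil} and Proposition \ref{prop:transfer}(i) give
\begin{equation}\label{e:V}
\|\mathcal V\|_{Y^b\to Y^{-b}}\le\ck K^{1-\delta},\qquad\|\mathcal V\|\lesssim K^\al ,
\end{equation}
where $\ck\ge1$ has uniformly bounded moments of all orders.

\subsection{Linear response}

For $\by=(y,y')\in\bE_K$ put
\[
|\by|_K^2=|\ka^{1/2}\Lambda y|^2+|\ka^{1/2}y'|^2,
\]
and let $|\cdot|_K^*$ be the dual norm. Adding mass and damping to the wave operator makes its inverse small enough to absorb \eqref{e:V}.

\begin{lemma}\label{lem:osc}
Let $h\in L^2(\R;E_K)$ be supported in $[0,T]$. Let $y$ vanish for $t<0$ and solve $\ddot y+\ka\dot y+\Lambda^2y=h$ for $t>0$. Then, with $\by=(y,\dot y)$ and $\by_0=\by(0+)$,
\[
K\|y\|_{Y^b}+\|\ka\dot y\|_{Y^b}+|\by(T)|_K\lesssim|\by_0|_K+\|h\|_{Y^{-b}} .
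\]
Here $\dot y$ is also extended by zero to $t<0$.
\end{lemma}

\begin{proof}
Fix a frequency $n$. The pair $(\Lambda y,\dot y)$ solves a linear system with matrix $\big(\begin{smallmatrix}0&\Lambda\\-\Lambda&-\ka\end{smallmatrix}\big)$. Since $\ka\le\Lambda$, its spectral projections are uniformly bounded. Its eigenvalues are $z_\pm=-\ka/2\pm i(\Lambda^2-\ka^2/4)^{1/2}$, and $|\mathrm{Im}\,z_\pm\mp\jb n|\le2\ka$.

Hence $e_\pm(t)=\1_{t>0}e^{z_\pm t}$ satisfies $|\hat e_\pm|\lesssim(\ka\mathsf m)^{-1}$. Because $b<1/2$, convolution with $\ka e_\pm$ is bounded from $Y^{-b}$ to $Y^b$, and $\|\ka^{1/2}\mathsf m^b\hat e_\pm\|_{L^2(\R)}\lesssim1$. The first fact bounds the Duhamel term in $Y^b$. The second bounds the homogeneous term in $Y^b$ and, by duality, the Duhamel term at time $T$. It remains to use $\ka\Lambda=K$ and to sum the squares over $n$.
\end{proof}

For $f\in C_b^\infty(\bE_K)$ we set
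\[
\|f\|_{K,p}=\|f\|_\infty+\big\|\,|\nabla f|_K^*\big\|_{L^p(\mu_K)},\qquad f_r=P^K_{T-r}f,\qquad\mathsf F_r=V_K''(\Pi_Ku_r)\Pi_K\nabla_vf_r(\bu_r).
\]
In the next proof, the extra mass and damping are supplied by a shift of the noise.

\begin{proposition}\label{prop:response}
We have $\|P_T^Kf\|_{K,4}\lesssim\|f\|_{K,8}$. Moreover, for every adapted $E_K$-valued process $\psi$ supported in $[0,T]$,
\begin{equation}\label{e:resp}
\Big|\E\int_0^T\jb{\psi_r,\mathsf F_r}\,dr\Big|\lesssim K^{1-\delta}\|\psi\|_{L^2(\Omega;Y^b)}\|f\|_{K,4}.
\end{equation}
\end{proposition}

\begin{proof}
By It\^o's formula, $f(\bu_T)-f_0(\bu_0)=\sqrt2\int_0^T\jb{\nabla_vf_r(\bu_r),dW_r}$. The Burkholder--Davis--Gundy inequality then shows that
\[
\mathcal Z=\Big(\int_0^T|\nabla_vf_r(\bu_r)|^2dr\Big)^{1/2}+|\nabla f(\bu_T)|_K^*
\]
satisfies $\|\mathcal Z\|_p\lesssim\|f\|_{K,p}$.

Let $y$ be an adapted square integrable solution of
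\[
\ddot y+\dot y+D^2y+\Pi_K\mathcal V\Pi_Ky=h^\sharp\quad\text{on }[0,T].
\]
Differentiate the equation $(\partial_r+\cl_K)f_r=0$ in space, and apply It\^o's formula to $\jb{\nabla f_r(\bu_r),\by(r)}$. This gives
\begin{equation}\label{e:dual}
\E\jb{\nabla f(\bu_T),\by(T)}=\E\jb{\nabla f_0(\bu_0),\by(0)}+\E\int_0^T\jb{\nabla_vf_r(\bu_r),h^\sharp_r}\,dr .
\end{equation}

Now let $\by_0$ be a bounded function of $\bu_0$, and let $h$ be adapted, square integrable and supported in $[0,T]$. Put $\mathcal R=|\by_0|_K+\|h\|_{Y^{-b}}$. Let $y^0$ be the solution in Lemma \ref{lem:osc} with data $\by_0$ and force $h$. Recursively, let $y^{j+1}$ be the solution with zero data and force $-\Pi_K\mathcal V\Pi_Ky^j$. These processes are adapted. By Lemma \ref{lem:osc} and \eqref{e:V},
\[
K\|y^j\|_{Y^b}+\|\ka\dot y^j\|_{Y^b}+|\by^j(T)|_K\lesssim_j(\ck K^{-\delta})^j\mathcal R .
\]
Take $J=\lceil1/\delta\rceil$ and $y=\sum_{j\le J}y^j$. Since $\Lambda^2=D^2+K$, the corresponding force in \eqref{e:dual} is
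\[
h^\sharp=h+\Pi_K\mathcal V\Pi_Ky^J-Ky-(\ka-1)\dot y .
\]
As $\al-1-J\delta\le0$, we get $\|h^\sharp-h\|_{L^2([0,T])}+|\by(T)|_K\lesssim\ck^J\mathcal R$. Therefore \eqref{e:dual} implies
\begin{equation}\label{e:control}
\Big|\E\jb{\nabla f_0(\bu_0),\by_0}+\E\int_0^T\jb{\nabla_vf_r(\bu_r),h_r}\,dr\Big|\lesssim\E[\ck^J\mathcal R\mathcal Z].
\end{equation}

For $h=0$, H\"older's inequality with exponents $(8,\frac43,8)$ and duality in $\by_0$ give the first claim. For $\by_0=0$ and $h=\Pi_K\mathcal V\psi$ we have $\mathcal R\le\ck K^{1-\delta}\|\psi\|_{Y^b}$. H\"older's inequality with exponents $(4,2,4)$ then gives \eqref{e:resp}.
\end{proof}

\subsection{Derivative with respect to the cutoff}

We can now estimate the effect of a change of scale on the semigroup.

\begin{proposition}\label{prop:deriv}
Let $1<K<N$ and $f,g\in C_b^\infty(\bE_K)$. Put $\tilde f=f\circ\mathbf X_K$ and $\tilde g=g\circ\mathbf X_K$. Then
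\[
\Big|\big\langle\tilde g,\partial_k\tilde P_T^k\tilde f\big\rangle_{L^2(\nu)}\Big|_{k=K}\lesssim K^{-1-\delta}\|f\|_{K,4}\|g\|_{K,4}.
\]
\end{proposition}

\begin{proof}
We may assume that $f,g$ are real and that $\|f\|_{K,4}=\|g\|_{K,4}=1$.

\noindent\textit{Step 1: Formula for the derivative.} For fixed $N$, the semigroups, their adjoints and the changes of coordinates preserve $C_b^\infty(\bE_N)$, with bounds uniform in $k$. The derivative in $k$ of the generator of \eqref{e:w} is a vector field of linear growth. By Duhamel's formula, $k\mapsto\tilde P_T^k\tilde f$ is therefore $C^1$ with values in $L^2(\nu)$.

In Gaussian coordinates, the form \eqref{e:form} depends on $k$ only through $G_k$. Put $g_r=(P_r^K)^*g$, the adjoint being taken in $L^2(\mu_K)$. By \eqref{e:G}, the quantity to be estimated equals
\[
\E\int_0^T\Big(\jb{\nabla_ug_r,\sfb_K'\nabla_vf_r}-\jb{\nabla_uf_r,\sfb_K'\nabla_vg_r}\Big)(\bu_r)\,dr .
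\]
Time reversal exchanges the two terms. So it suffices to bound
\[
\cq=\E\int_0^T\jb{\nabla_ug_r(\bu_r),D^{-2}\dot\Pi_K\mathsf F_r}\,dr .
\]

Let $\iota e=(e,0)$, let $\mathsf h_r=(D^{-1}\nabla_ug_r,\nabla_vg_r)$, and let $\mathsf G_r=V_K''(\Pi_Ku_r)\Pi_K\nabla_vg_r(\bu_r)$. The operator $\cl_K^*$ is obtained from $\cl_K$ by reversing the sign of the Hamiltonian drift. Differentiating $\partial_rg_r=\cl_K^*g_r$, we find
\[
\partial_r\mathsf h_r=\cl_K^*\mathsf h_r+\bL\mathsf h_r+\iota D^{-1}U_K''\nabla_vg_r .
\]
Consequently
\[
\mathsf h_r(\bu_r)=\E\Big[e^{r\bL}\mathsf h_0(\bu_0)+\int_0^re^{(r-s)\bL}\iota D^{-1}\Pi_K\mathsf G_s\,ds\ \Big|\ \bu_r\Big].
\]
Since $\mathsf F_r$ is a function of $\bu_r$, we obtain $\cq=\cq_1+\frac12\cq_2$, where
\begin{align*}
\cq_1&=\E\int_0^T\jb{D^{-1}\dot\Pi_K\iota^*e^{r\bL}\mathsf h_0(\bu_0),\mathsf F_r}\,dr,\\
\cq_2&=\E\iint_{0<s<r<T}\jb{\dot C_Ke^{(r-s)\bL}\iota\mathsf G_s,\iota\mathsf F_r}\,ds\,dr .
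\end{align*}

\noindent\textit{Step 2: Bound on $\cq_1$.} The symbol of $D^{-1}\dot\Pi_K$ is $O(K^{-2})$. On its support we have $\ka\asymp1$ and $\Lambda\asymp D$, so the corresponding part of $\mathsf h_0$ is $O(|\nabla g|_K^*)$. By Lemma \ref{lem:waves}, the adapted process paired with $\mathsf F_r$ has norm $O(K^{-2})$ in $L^2(\Omega;Y^b)$. Hence \eqref{e:resp} gives $|\cq_1|\lesssim K^{-1-\delta}$.

\noindent\textit{Step 3: Bound on $\cq_2$.} For a dyadic subinterval $I$ of $[0,T]$, let $m_I$ be its midpoint and let $I^-,I^+$ be its two halves. The squares $I^-\times I^+$ partition $\{s<r\}$ up to a null set. The past and the future are independent given $\bu_{m_I}$. Therefore
\[
\cq_2=\sum_I\E\jb{\dot C_K\mathsf G_I,\mathsf F_I},
\]
where
\[
\mathsf F_I=\E\Big[\int_{I^+}e^{(r-m_I)\bL^\top}\iota\mathsf F_r\,dr\,\Big|\,\bu_{m_I}\Big],\qquad
\mathsf G_I=\E\Big[\int_{I^-}e^{(m_I-s)\bL}\iota\mathsf G_s\,ds\,\Big|\,\bu_{m_I}\Big].
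\]

Fix $j\ge0$, and let the next sums run over the intervals of length $2^{-j}T$. The process
\[
\psi_r=\sum_I\1_{I^+}(r)\,\iota^*e^{(r-m_I)\bL}\mathsf F_I
\]
is adapted. By \eqref{e:resp} and Lemma \ref{lem:waves},
\[
\sum_I\E|\mathsf F_I|^2=\E\int_0^T\jb{\psi_r,\mathsf F_r}\,dr\lesssim K^{1-\delta}2^{-j(\frac12-b)}\Big(\sum_I\E|\mathsf F_I|^2\Big)^{1/2}.
\]
Thus $\sum_I\E|\mathsf F_I|^2\lesssim K^{2-2\delta}2^{-j(1-2b)}$. The same bound holds for $\mathsf G_I$ by time reversal, since the map $v\mapsto-v$ conjugates $\bL$ to $\bL^\top$. Finally $\|\dot C_K\|\lesssim K^{-3}$. The Cauchy--Schwarz inequality and summation over $j$ give $|\cq_2|\lesssim K^{-1-2\delta}$.
\end{proof}

The gradient bound in Proposition \ref{prop:response} lets us test the derivative against the solution itself. This turns the weak estimate into a strong one.

\begin{corollary}\label{cor:rate}
Let $1\le K\le N$, $T\le T_0$, $f\in C_b^\infty(\bE_K)$ and $\tilde f=f\circ\mathbf X_K$. Then
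\begin{equation}\label{e:rate}
\|\tilde P_T^N\tilde f-\tilde P_T^K\tilde f\|_{L^2(\nu)}\lesssim K^{-\delta/2}\big(\|\tilde f\|_\infty+\|\nabla\tilde f\|_\infty\big).
\end{equation}
\end{corollary}

\begin{proof}
We first express the norms $\|\cdot\|_{k,p}$ in Gaussian coordinates. Let $\Lambda$ be the multiplier of scale $k$. For $j\le k$, the ratio of its extreme values on $E_j$ is at most $\jb j$. So \eqref{e:b} gives $\|\Lambda^{1/2}\sfb_j'\Lambda^{-1/2}\|\lesssim\jb j^{\al-5/2}$, which is integrable. By \eqref{e:G}, the operators $\Lambda^{1/2}G_k^{\pm1}\Lambda^{-1/2}$ are uniformly bounded. For $\tilde g=g\circ\mathbf X_k$ we deduce
\[
|\nabla g|_k^*\asymp\big|(k\Lambda)^{-1/2}D\nabla_q\tilde g\big|+\big|(\Lambda/k)^{1/2}\nabla_v\tilde g\big| .
\]
For fixed $\tilde g$, the right-hand side is nonincreasing in $k$. It is $O(|\nabla\tilde g|)$ if $\tilde g$ is a function on $\bE_k$.

Assume that $f$ is real and that $\|\tilde f\|_\infty+\|\nabla\tilde f\|_\infty=1$. For $K<k<N$, put $\tilde g=\tilde P_T^k\tilde f-\tilde P_T^K\tilde f\in C_b^\infty(\bE_k)$. By Proposition \ref{prop:response} and the preceding paragraph, $\tilde f\circ\mathbf X_k^{-1}$ and $\tilde g\circ\mathbf X_k^{-1}$ have bounded $\|\cdot\|_{k,4}$ norms. Proposition \ref{prop:deriv} at scale $k$ yields
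\[
\partial_k\|\tilde P_T^k\tilde f-\tilde P_T^K\tilde f\|^2_{L^2(\nu)}=2\jb{\tilde g,\partial_k\tilde P_T^k\tilde f}_{L^2(\nu)}\lesssim k^{-1-\delta}.
\]
We integrate from $K$ to $N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We restore the dependence on $N$ and write $X_k^N$, $\mathbf X_k^N$ and $\tilde P^{N,k}_t$.

\noindent\textit{Step 1: The transport maps converge.} For fixed $K$, Proposition \ref{prop:V}(iii), the bounds \eqref{e:b} and Gronwall's lemma show that $(X_K^N)^{\pm1}$ converge pointwise as $N\to\infty$. The limit $X_K^\infty$ is the flow of a vector field that again satisfies \eqref{e:b}. For $K\le k\le N\le\infty$, with $k$ finite, \eqref{e:b} and Lemma \ref{lem:transport}(ii) give
\[
\sup_\vp\|(X_k^N)^{\pm1}(\vp)-(X_K^N)^{\pm1}(\vp)\|_{L^\infty}\lesssim K^{\al-2}.
\]
Hence $X=\lim_KX_K^\infty$ is a homeomorphism of $H^{-s}$, and $X_N^N\to X$ pointwise. Put $\mathbf X(q,v)=(X(D^{-1}q),v)$. By Lemma \ref{lem:transport}(i), $\rho_N$ converges weakly to the image $\rho$ of $\nu$ under $\mathbf X$. Since $X_N^N-\mathrm{id}$ is uniformly bounded, the measures $\rho_N$ have uniformly bounded moments in $\ch^{-s}$ for every $s>0$.

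\noindent\textit{Step 2: The semigroups converge.} Let $\tilde f\in C_b^\infty(\bE_R)$ and fix $K\ge\max(R,1)$. The drifts of \eqref{e:eff} on $\bE_K$ are Lipschitz uniformly in $N$, and converge locally uniformly. Together with Step 1, this shows that $\tilde P_t^{N,K}\tilde f$ converges in $L^2(\nu)$ as $N\to\infty$, uniformly for $t\le T_0$.

Since $K$ is arbitrary, \eqref{e:rate} shows that $\tilde P_t^{N,N}\tilde f$ is Cauchy in the same sense. These operators are contractions and such functions $\tilde f$ are dense. Therefore $\tilde P_t^{N,N}$ converges strongly on $L^2(\nu)$, locally uniformly in $t$. The limit $\tilde P_t$ is a strongly continuous Markov semigroup preserving $\nu$. Define $P_t$ on $L^2(\rho)$ by $(P_tf)\circ\mathbf X=\tilde P_t(f\circ\mathbf X)$.

Let $f_0,\dots,f_m$ be bounded and continuous on $\ch^{-s}$. Multiplication by $f_i\circ\mathbf X_N^N$ converges strongly to multiplication by $f_i\circ\mathbf X$. Write $\bu_N=(u_N,\partial_tu_N)$. For $t_0<\dots<t_m$ we obtain
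\begin{equation}\label{e:fdd}
\lim_{N\to\infty}\E\prod_{i=0}^mf_i(\bu_N(t_i))=\int f_0\,P_{t_1-t_0}\big(f_1\cdots P_{t_m-t_{m-1}}f_m\big)\,d\rho .
\end{equation}

\noindent\textit{Step 3: Tightness.} Let $e$ be a normalized real Fourier mode of frequency $n$. For $0<r\le1$, put $\Delta_r=\jb{\partial_tu_N(r)-\partial_tu_N(0),e}$. We claim that for every integer $m\ge1$,
\begin{equation}\label{e:incr}
\|\Delta_r\|_m\lesssim\jb n\,r^{1/4}.
\end{equation}
If $|n|\ge N$, the mode evolves linearly and \eqref{e:incr} is clear. If $r\le N^{-4}$, it follows from \eqref{e:sgN}, because the nonlinear force is $O(N^\al)$.

In the remaining case put $K=\min(N,\jb nr^{-m/\delta})$, so that $K^{-1}\le r^{1/4}$. Let $\phi=e^{ia\jb{v,e}}$ with $0\le a\le1$. This function is unaffected by the changes of coordinates. For the linear solution, $\|\phi(\omega(r))-\phi(\omega(0))\|_{2m}\lesssim\jb nr^{1/2}$. So Proposition \ref{prop:transfer}(ii), with $\ep=\delta/(4m)$, gives
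\[
\|\phi(w_r)-\phi(w_0)\|_{2m}\lesssim\jb nr^{1/4}
\]
for the dynamics at scale $K$.

The $2m$-th power of the left-hand side is a fixed linear combination of the numbers $\int\phi^{-j}\tilde P_r^{N,K}\phi^j\,d\nu$ with $|j|\le m$. If $K<N$, then by \eqref{e:rate} these numbers change by $O(K^{-\delta/2})=O(r^{m/2})$ when $K$ is replaced with $N$. In all cases, therefore, $\|e^{ia\Delta_r}-1\|_{2m}\lesssim\jb nr^{1/4}$. Integration over $a$ gives the same bound for $\|\min(1,|\Delta_r|)\|_{2m}$. Since $\partial_tu_N(t)$ is a white noise, $\|\Delta_r\|_{2m}\lesssim1$. Now \eqref{e:incr} follows from $|\Delta_r|\le(1+|\Delta_r|)\min(1,|\Delta_r|)$.

Sum \eqref{e:incr} over the modes, and use $u_N(r)-u_N(0)=\int_0^r\partial_tu_N\,dt$. This shows that $\|\bu_N(r)-\bu_N(0)\|_{\ch^{-2}}$ is $O(r^{1/4})$ in every $L^m$. We interpolate with the moment bounds in $\ch^{-s/2}$ from Step 1. Stationarity and Kolmogorov's criterion then give tightness in $C(\R_+;\ch^{-s})$.

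\noindent\textit{Step 4: Conclusion.} By tightness and \eqref{e:fdd}, $\bu_N$ converges in law. Formula \eqref{e:fdd} says that the limit $(u,v)$ is a stationary Markov process with semigroup $P_t$ and invariant law $\rho$. The identity $v=\partial_tu$ passes to the limit. \qed

\begin{remark}
For $\lambda\ne0$ the limit is not the linear dynamics. Indeed, let $N\ge2k$, let $(u,v)$ have law $\rho_N$, and let $\vp$ be an independent free field. Then $(\Pi_ku+(1-\Pi_k^2)^{1/2}\vp,v)$ has law $\mu_k$. If $\rho$ were equal to $\mu$, the limit of $\nabla U_k$ would thus vanish. For large $k$, this contradicts \eqref{e:hess} on constant functions near $0$.
\end{remark}

\appendix

\section{Proof of Proposition \ref{prop:V}}\label{sec:app}

We adapt the Mayer expansion of \cite{BK,BB} to the cutoff $\Pi_N$. For $k\ge1$, Poisson summation shows that the kernel of $\dot C_k$ satisfies
\begin{equation}\label{e:Cdot}
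|\nabla^i\dot C_k(x)|\lesssim k^{i-1}(1+k|x|)^{-10}\quad(0\le i\le2),\qquad\dot C_k(0)=\frac1{2\pi k}+O(k^{-2}).
\end{equation}

\noindent\textit{Step 1: The expansion.} For points $x_i\in\T^2$ and charges $\sigma_i=\pm1$, let $\sK_k(I)$ be the joint cumulant of the variables $\gamma_Ne^{i\beta\sigma_l\zeta_k(x_l)}$, $l\in I$. We write $\sK_k^{(m)}$ when $I=\{1,\dots,m\}$. With $z=\lambda/(2\beta)$, the cumulant expansion reads
\begin{equation}\label{e:mayer}
V_k(\vp)=-\sum_{m\ge1}\frac{z^m}{m!}\sum_\sigma\int\sK_k^{(m)}\,e^{i\beta\sum_l\sigma_l\vp(x_l)}\,dx_1\cdots dx_m .
\end{equation}
A priori it holds for small $|z|$, depending on $N$. Put
\[
\dot C_j(I_1,I_2)=\sum_{l\in I_1,\,l'\in I_2}\sigma_l\sigma_{l'}\dot C_j(x_l-x_{l'}),\qquad\mathsf W_{k,j}(I)=\frac{\beta^2}2\int_k^j\dot C_{j'}(I,I)\,dj'\ge0 .
\]
The joint moments are $\gamma_N^{|I|}e^{-\mathsf W_{k,N}(I)}$. Hence
\[
\sK_k^{(1)}=\gamma_k,\qquad\sK_k^{(2)}=\gamma_k^2\Big(\exp\Big(-\beta^2\sigma_1\sigma_2\int_k^N\dot C_j(x_1-x_2)\,dj\Big)-1\Big).
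\]
Differentiating the relation between moments and cumulants in $k$ gives, for $|I|\ge2$,
\begin{equation}\label{e:rec}
\sK_k(I)=-\frac{\beta^2}2\int_k^Ne^{-\mathsf W_{k,j}(I)}\sum_{I=I_1\sqcup I_2}\dot C_j(I_1,I_2)\,\sK_j(I_1)\sK_j(I_2)\,dj .
\end{equation}
The sum runs over ordered pairs of nonempty sets.

Let $\mathsf w_k(I)=\min(1,k|x_l-x_{l'}|)$ if $I=\{l,l'\}$ is a pair of opposite charges, and let $\mathsf w_k(I)=1$ otherwise. Define
\[
a_m(k)=\sum_\sigma\int\mathsf w_k\,\sup_{N\ge k}|\sK_k^{(m)}|\,dx_2\cdots dx_m .
\]
By translation invariance this does not depend on $x_1$. We claim that
\begin{equation}\label{e:am}
a_m(k)\le C^m(m-1)!\,k^{2-m(2-\al)},\qquad k\ge1 .
\end{equation}
Opposite charges turn $\dot C_j$ into a first or second difference. So \eqref{e:Cdot} has the following consequence, which we use repeatedly. If all the points of $I_2$ are translated by $y$, then
\begin{equation}\label{e:dip}
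\int_{\T^2}|\dot C_j(I_1,I_2)|\,dy\lesssim j^{-3}|I_1||I_2|\,\mathsf w_j(I_1)\mathsf w_j(I_2).
\end{equation}

\noindent\textit{Step 2: The cases $m\le3$.} The case $m=1$ is clear. For $m=2$, put $x=x_1-x_2$. By \eqref{e:Cdot}, when $k|x|\le1$,
\[
-C\le\int_k^N\dot C_j(x)\,dj\le\frac1{2\pi}\log\frac1{k|x|}+C .
\]
When $k|x|\ge1$, this integral is $O((k|x|)^{-10})$. Thus $|\sK_k^{(2)}|\lesssim k^{2\al}(1+k|x|)^{-10}$ for equal charges, and $|\sK_k^{(2)}|\lesssim|x|^{-2\al}(1+k|x|)^{-7}$ for opposite charges. Since $2\al<3$,
\begin{equation}\label{e:a2}
\int\mathsf w_k\,(1+k|x|)^2\sup_N|\sK_k^{(2)}|\,dx\lesssim k^{2\al-2}.
\end{equation}

For $m=3$, let $\mathsf d$ be the diameter of the three points. The total charge is odd, so $\dot C_j(I,I)\ge\dot C_j(0)-C\mathsf d$. We use this bound for scales below $1/\mathsf d$, and positivity for the other scales. This gives
\[
e^{-\mathsf W_{k,j}(I)}\lesssim(k/j)^\al(1+j\mathsf d)^\al .
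\]
By \eqref{e:Cdot}, inserting $(1+j\mathsf d)^\al$ in \eqref{e:dip} costs at most a factor $(1+j|x|)^2$, where $x$ is the separation of the pair in \eqref{e:rec}. Hence \eqref{e:rec} and \eqref{e:a2} yield
\[
a_3(k)\lesssim\int_k^\infty(k/j)^\al\,j^{-3}\,j^\al\,j^{2\al-2}\,dj\lesssim k^{3\al-4}.
\]

\noindent\textit{Step 3: The case $m\ge4$.} Let $c_m=\sup_{k\ge1}k^{m(2-\al)-2}a_m(k)/(m-1)!$. Since $\al<3/2$, we have $m(2-\al)-2\ge(\frac32-\al)m$ for $m\ge4$. Relations \eqref{e:rec} and \eqref{e:dip}, together with $\mathsf W\ge0$, give
\[
c_m\le\frac{Cm}{m(2-\al)-2}\sum_{m_1+m_2=m}c_{m_1}c_{m_2}\le C'\sum_{m_1+m_2=m}c_{m_1}c_{m_2}.
\]
Comparison with the Catalan numbers proves \eqref{e:am}.

\noindent\textit{Step 4: Large scales.} For $h\in E_k$ and $p\in\{1,2\}$, Bernstein's inequality gives
\[
\|h(\cdot+x)-h\|_{L^p}\lesssim\min(1,k|x|)\|h\|_{L^p}.
\]
Differentiating \eqref{e:mayer} in the direction $h$ produces the factor $i\beta\sum_l\sigma_lh(x_l)$, and this supplies the weight $\mathsf w_k$.

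By \eqref{e:am}, for $\|\mathrm{Im}\,\vp\|_{L^\infty}\le1$, the $m$-th term of $\jb{\nabla V_k(\vp),h}$ is therefore at most $(C|z|)^mk^{2-m(2-\al)}\|h\|_{L^1}$. Likewise, the $m$-th term of the Hessian has norm at most $(C|z|)^mk^{2-m(2-\al)}$.

Fix $k_0$ large, depending on $\lambda$. For $k\ge k_0$, these series and \eqref{e:mayer} converge on a complex disc containing $\lambda/(2\beta)$. Since $e^{-V_k}$ is entire in $z$, the identity \eqref{e:mayer} extends to that value. Summing over $m\ge1$ gives (i), and summing over $m\ge2$ gives (ii).

At distinct points the joint moments converge as $N\to\infty$, by \eqref{e:Cdot}, and so do the cumulants. The supremum over $N$ is inside the integral defining $a_m(k)$. Dominated convergence therefore proves (iii).

\noindent\textit{Step 5: Bounded scales.} For $k\le k_0$, let $\zeta\in E_{k_0}$ be Gaussian with covariance $\int_k^{k_0}\dot C_j\,dj$. For $h\in E_k$,
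\[
\jb{\nabla V_k(\vp),h}=\frac{\E\big[\jb{\nabla V_{k_0}(\vp+\zeta),h}\,e^{-V_{k_0}(\vp+\zeta)}\big]}{\E\big[e^{-V_{k_0}(\vp+\zeta)}\big]} .
\]
By Step 4, $|\mathrm{Im}\,V_{k_0}|\le1$ on a strip of some width $c>0$ independent of $N$. On this strip the denominator has modulus at least $\cos(1)\,\E|e^{-V_{k_0}(\vp+\zeta)}|$. This proves (i), and (ii) follows from Cauchy's estimate because $k$ is bounded. Finally, $V_{k_0}-V_{k_0}(0)$ is Lipschitz uniformly in $N$ and converges pointwise. So (iii) follows by dominated convergence. \qed

\end{document}
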